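# Asymptotically maximal real hypersurfaces in symplectic and projective manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gayet constructed real symplectic hypersurfaces of degree $k$ with at least $\varepsilon k^{n/2}$ real components in any closed rational real symplectic $2n$-manifold with non-empty real locus. We construct hypersurfaces with $\frac{k^n}{n!}\int\omega^n+O(k^{n-1})$ real components, for which the Smith–Thom inequality is an equality up to $O(k^{n-1})$. We obtain asymptotically maximal complete intersections of every codimension as well. We also prove that every smooth real projective variety with a real point contains asymptotically maximal algebraic hypersurfaces and complete intersections. This answers a question raised by Ancona.

## 1. Introduction

Homology has coefficients in $\mathbb F_2$. We write $b_i$ for the Betti numbers and $b=\sum b_i$. Let $n\ge2$. We consider two settings.

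* **(S)** $(X,\omega)$ is a closed connected symplectic $2n$-manifold, and $c$ is an antisymplectic involution with fixed locus $\mathbb RX\neq\emptyset$. $L$ is a Hermitian line bundle with a connection of curvature $-2\pi i\omega$, and with an antilinear involution that covers $c$ and preserves the metric and the connection.
* **(A)** $X$ is a smooth, geometrically connected real projective variety of dimension $n$ with $\mathbb RX\ne\emptyset$, and $L$ is an ample line bundle defined over $\mathbb R$.

If $[\omega]$ is integral and $L_0$ has curvature $-2\pi i\omega$, then $L_0\otimes\overline{c^*L_0}$ is a bundle as in (S) for $2\omega$. So (S) applies to a multiple of any rational form. Irrational forms are discussed at the end of Section 4.

Sections, maps and charts are called *real* if they commute with the involutions. Fix $1\le r\le n$ and put
$$V=\int_Xc_1(L)^n,\qquad \gamma=\binom{n-1}{r-1}.$$
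A *real complete intersection of degree $k$* is the zero set $Z$ of a real section of $(L^k)^{\oplus r}$ that is transverse to zero. In (A) the section must be algebraic. In (S), $Z$ must be symplectic, and its symplectic orientation must be its orientation as a zero set. Thus $Z$ is Poincaré dual to $k^r[\omega]^r$. For $r=1$ we say *hypersurface*.

The Smith–Thom inequality states that $b(\mathbb RZ)\le b(Z)$. Algebraic complete intersections, and those of Donaldson and Auroux [Do, Au], satisfy the Lefschetz hyperplane theorem. For them $b(Z)=|\chi(Z)|+O(1)$, and the adjunction formula gives
$$b(Z)=\gamma Vk^n+O(k^{n-1}).\tag{1}$$
A sequence $Z_k$ is *asymptotically maximal* if $b(\mathbb RZ_k)\sim b(Z_k)\sim\gamma Vk^n$.

### Previous results

In (S), Gayet [Ga] constructed hypersurfaces with $b_0(\mathbb RZ_k)\ge\varepsilon k^{n/2}$, for large $k$ divisible by a fixed integer. He showed that this order is optimal for asymptotically holomorphic, uniformly transverse sections. For $n=2$, Gayet and Welschinger [GW, §4.2] observed that Harnack's method improves the bound to $\varepsilon k^2$, with an unspecified $\varepsilon>0$. I know of no general improvement for $n\geq 3$.

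In (A), asymptotically maximal hypersurfaces were known in projective spaces (Itenberg–Viro [IV]), in toric varieties (Bertrand [Be], who also treats complete intersections), and in surfaces [GW, Theorem 5]. For arbitrary $X$, Ancona [An] obtained $b_i(\mathbb RZ_k)\ge\varepsilon k^n$ with an unspecified $\varepsilon>0$, in every codimension. He records the existence of asymptotically maximal hypersurfaces as an open problem [An, §1.1].

### New results

Let $\nu_{n,i}$ be the proportion of permutations of $n$ letters with exactly $i$ descents, for $0\le i\le n-1$. It is also the leading coefficient, as a polynomial in the degree, of the Hodge number $h^{i,n-1-i}$ of a hypersurface in $\mathbb P^n$. These numbers are positive, their sum is $1$, and $\nu_{n,0}=1/n!$.

**Theorem 1.** *In either setting, for every sufficiently large $k$ there is a real complete intersection $Z_k$ of degree $k$ and codimension $r$ with*
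$$b(\mathbb RZ_k)=\gamma Vk^n+O(k^{n-1}),\qquad b(Z_k)=\gamma Vk^n+O(k^{n-1}).$$
*For $r=1$ one can require in addition that*
$$b_i(\mathbb RZ_k)=\nu_{n,i}Vk^n+O(k^{n-1})\qquad(0\le i\le n-1).$$
*In particular, $\mathbb RZ_k$ then has $Vk^n/n!+O(k^{n-1})$ connected components.*

Theorem 1 comes from a statement that transplants real affine varieties into $X$. For a smooth map $f$ from an open subset of $\mathbb R^n$ to $\mathbb R^r$, let $M(f)$ be the manifold of those zeros of $f$ at which $f$ is a submersion.

**Theorem 2.** *In either setting there are positive integers $a,K$ with the following property. Let $k\ge K$, let $P:\mathbb R^n\to\mathbb R^r$ be a polynomial map of degree at most $k/a-K$, and let $U$ be a relatively compact open subset of $M(P)$. Then there is a real complete intersection $Z$ of degree $k$ such that*

1. *$\mathbb RZ$ contains $a^nV$ pairwise disjoint open subsets diffeomorphic to $U$;*
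2. *$b(Z)\le\gamma Vk^n+Kk^{n-1}$.*

**Corollary 3.**

*(a) In (S) with $n=2$, the largest number of real components of a $c$-invariant symplectic surface dual to $k[\omega]$ is $Vk^2/2+O(k)$.*

*(b) Suppose $\mathbb P^n$ contains smooth real hypersurfaces $A_m$ of all large degrees $m$ with $b_i(\mathbb RA_m)\ge(\zeta-o(1))m^n$. Then, in either setting, $X$ contains real hypersurfaces with $b_i(\mathbb RZ_k)\ge(\zeta-o(1))Vk^n$.*

*(c) Let $\Sigma\subset\mathbb R^n$ be a closed connected submanifold of codimension $r$ with trivial normal bundle. There is $c_\Sigma>0$, independent of $(X,L)$, such that in either setting and for all large $k$, some $\mathbb RZ_k$ has at least $c_\Sigma Vk^n$ components diffeomorphic to $\Sigma$.*

Part (b) applies, for example, to Bihan's value $\zeta=13/36$ for $n=3$, $i=0$ [Bi], and to Arnal's families [Ar]. In (A), part (c) with a constant depending on $(X,L)$ is due to Ancona [An].

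There is no conflict with Gayet's upper bound, because our sections of $L^k$ are not uniformly transverse. We use Donaldson's theory only in two fixed degrees $a$ and $a+1$. From sections of these degrees we build a singular symplectic variety of degree $k$ with $a^nV$ real singular points that account for almost all the topology. We then smooth those points in a prescribed way.

Several ideas are borrowed. The rescalings in Lemma 6 and §4.5 follow Viro's patchworking [Vi], and Sturmfels' version of it for complete intersections [St]. Section 3 uses a flag as in the theory of Newton–Okounkov bodies [LM]. The Chebyshev substitution is Chmutov's device. The division into angular sectors in Lemma 9 comes from Khovanskii's theory of fewnomials [Kh].

## 2. Affine models, and reduction to Theorem 2

**Lemma 4.** *Suppose smooth maps $f_\tau$ converge to $f$ in $C^1_{\rm loc}$ as $\tau\to0$, and $U$ is a relatively compact open subset of $M(f)$. For small $\tau$ there are open embeddings $U\to M(f_\tau)$, converging uniformly to the inclusion.*

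*Proof.* Take a tubular neighbourhood of a slightly larger relatively compact part of $M(f)$, and apply the implicit function theorem in its fibres. ∎

For a $d$-manifold $M$ without boundary, possibly non-compact, let $\beta_i(M)$ be the rank of the intersection pairing $H_i(M)\times H_{d-i}(M)\to\mathbb F_2$. Put $\beta=\sum\beta_i$. We use three properties.

* If $U\subset M$ is open, then $\beta_i(U)\le\beta_i(M)$, since inclusion preserves intersection numbers. If $\beta(M)<\infty$, equality holds for all $i$ for some relatively compact $U$, since cycles are compact.
* Each $\beta_i$ is additive under disjoint unions. By the Künneth formula, $\beta$ is multiplicative under products.
* If $M$ is closed, then $\beta_i(M)=b_i(M)$. If moreover $Y\subset M$ is a compact subpolyhedron, then $\beta_i(M\setminus Y)\ge b_i(M)-2b(Y)$. Indeed, for each $j$ the cokernel of $H_j(M\setminus Y)\to H_j(M)$ embeds in $H_j(M,M\setminus Y)\cong H^{d-j}(Y)$.

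**Lemma 5.** *Let $A\subset\mathbb P^d$ be a smooth real hypersurface of degree $m$. In general real coordinates,*
$$\beta_i\big(\mathbb RA\cap(\mathbb R^*)^d\big)\ge b_i(\mathbb RA)-O(m^{d-1}),$$
*with a constant depending only on $d$.*

*Proof.* Choose coordinates in which $A$ is transverse to all coordinate subspaces. Let $Y$ be the intersection of $\mathbb RA$ with the union of the coordinate hyperplanes. The Smith–Thom inequality in each coordinate subspace and Mayer–Vietoris give $b(Y)=O(m^{d-1})$. ∎

We use the following theorem of Itenberg and Viro [IV]; see also [Ar, §1] for this formulation.

> **(IV)** For each $d\ge1$ there are smooth real hypersurfaces $A_m\subset\mathbb P^d$ of degree $m$ with $b_i(\mathbb RA_m)=\nu_{d,i}m^d+O(m^{d-1})$ for $0\le i\le d-1$.

The models we need in higher codimension follow from it.

**Lemma 6.** *For large $m$ there is a polynomial map $P:\mathbb R^n\to\mathbb R^r$ of degree at most $m$ with $\beta(M(P))\ge\gamma m^n-O(m^{n-1})$.*

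*Proof.* Let $I$ range over the intervals of $\{0,\dots,n\}$ with $d_I:=|I|-1\ge1$. By (IV) and Lemma 5, there is a real form $Q_I$ of degree $m-|I|$ in the variables $(x_j)_{j\in I}$ whose regular zero set in the torus $(\mathbb R^*)^I/\mathbb R^*$ has $\beta\ge m^{d_I}-O(m^{d_I-1})$. Put
$$R=\sum_I\lambda^{|I|}\,Q_I\prod_{j\in I}x_j .$$
Let $R_I$ be obtained from $R$ by setting $x_j=0$ for $j\notin I$. As $\lambda\to\infty$, we have $\lambda^{-|I|}R_I\to Q_I\prod_{j\in I}x_j$. By Lemma 4 we can fix $\lambda$ so that, for every $I$, the regular zero set $M_I$ of $R_I$ in its torus satisfies $\beta(M_I)\ge m^{d_I}-O(m^{d_I-1})$.

For small $\tau>0$ define
$$P_i(x)=R(1,\tau^{-i}x_1,\tau^{-2i}x_2,\dots,\tau^{-ni}x_n),\qquad 1\le i\le r.$$
Consider one of the $\gamma$ sequences $0=p_0<p_1<\dots<p_r=n$, and let $I_i=\{p_{i-1},\dots,p_i\}$. Define $\psi$ by $\psi(0)=0$ and $\psi(j)-\psi(j-1)=i$ for $p_{i-1}<j\le p_i$. The function $j\mapsto\psi(j)-ij$ attains its minimum $\mu_i$ exactly on $I_i$. Substituting $x_j=\tau^{\psi(j)}y_j$ and setting $y_0=1$, we get
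$$\tau^{-m\mu_i}P_i\longrightarrow R_{I_i}(y)\qquad(\tau\to0).$$

In the coordinates $y_j/y_{j-1}$ on $(\mathbb R^*)^n$, the limiting equations involve disjoint sets of variables, up to monomial factors. Their regular zero set therefore contains $\prod_iM_{I_i}$, which has $\beta\ge m^n-O(m^{n-1})$. By Lemma 4, a relatively compact open part with the same $\beta$ embeds in $M(P)$, in a region where $|x_j|\asymp\tau^{\psi(j)}$ for all $j$. Different sequences give different functions $\psi$, so these $\gamma$ regions are disjoint for small $\tau$. ∎

**Proof of Theorem 1 from Theorem 2.** Take $m=\lfloor k/a\rfloor-K$ and $P$ from Lemma 6. Choose $U$ with $\beta(U)=\beta(M(P))$. Then
$$\gamma Vk^n-O(k^{n-1})\le a^nV\beta(U)\le b(\mathbb RZ)\le b(Z)\le\gamma Vk^n+Kk^{n-1}.$$
For $r=1$, use instead the polynomial given by (IV) and Lemma 5. This gives $b_i(\mathbb RZ)\ge\nu_{n,i}Vk^n-O(k^{n-1})$ for every $i$. Since $\sum_i\nu_{n,i}=1$, the bound on $b(Z)$ gives the matching upper bounds. ∎

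**Proof of Corollary 3.** (a) The lower bound is Theorem 1. Conversely, let $Z$ be a real symplectic surface dual to $k[\omega]$. Its components $Z'$ are disjoint and satisfy $Z'\cdot Z'=k\int_{Z'}\omega>0$, so there are at most $b_2^+(X)$ of them. By adjunction,
$$2b_0(\mathbb RZ)\le b(Z)=4b_0(Z)-\chi(Z)=Vk^2+O(k).$$

(b) Apply Lemma 5 to $A_m$ and argue as for Theorem 1.

(c) The submanifold $\Sigma$ is the regular zero set of a map defined near it. By polynomial approximation and Lemma 4, there is a polynomial map $Q$ such that $M(Q)$ has a component diffeomorphic to $\Sigma$, inside some cube $(-\kappa,\kappa)^n$. Let $T_d$ be the Chebyshev polynomial of degree $d$. Then $\kappa T_d$ maps $d$ disjoint intervals diffeomorphically onto $(-\kappa,\kappa)$. Hence, for $P=Q(\kappa T_d(x_1),\dots,\kappa T_d(x_n))$, the manifold $M(P)$ has at least $d^n$ components diffeomorphic to $\Sigma$. Apply Theorem 2 with $d=\lfloor(k/a-K)/\deg Q\rfloor$. Any $c_\Sigma<(\deg Q)^{-n}$ works. ∎

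## 3. Proof of Theorem 2 in the algebraic setting

Choose $a$ with $L^a$ very ample, and choose $p\in\mathbb RX$. By the theorems of Bertini and Lefschetz, general real sections $s_1,\dots,s_{n-1}$ of $L^a$ vanishing at $p$ cut out transversally a smooth connected curve $C$. Let $g$ be its genus, and put $e=\deg L^a|_C=a^nV$. In a real trivialization of $L$ near $p$, complete $z'=(s_1,\dots,s_{n-1})$ to real holomorphic coordinates $(z',z_n)$ centred at $p$.

Take $K\ge 2g$ so large that, for all $l\ge K$, the bundle $L^l$ is very ample and $H^0(X,L^l)\to H^0(C,L^l)$ is onto. Let $(\alpha,i)\in\mathbb N^{n-1}\times\mathbb N$ satisfy
$$|\alpha|+i/e\le k/a-K,\tag{2}$$
and put $l=k-a|\alpha|$. Then $l\ge K$, and $L^l|_C(-ip)$ has degree $le/a-i\ge eK\ge2g$. So this bundle has no base point. Hence there is a real section $\sigma$ of $L^l$ on $X$ such that, near $p$,
$$\sigma=z_n^i(1+O(z_n))+O(|z'|).$$
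Put $f_{\alpha,i}=s^\alpha\sigma\in H^0(X,L^k)$.

Choose an integer $N$ larger than every $i$ allowed by (2). As $\delta\to0^+$,
$$\delta^{-N|\alpha|-i}f_{\alpha,i}(\delta^Nw',\delta w_n)\longrightarrow w'^\alpha w_n^i$$
locally uniformly on $\mathbb C^n$, and hence in $C^1_{\rm loc}$. Taking linear combinations, every real polynomial map $\tilde P$ whose monomials satisfy (2) is a $C^1_{\rm loc}$ limit of maps $F_\delta(\delta^Nw',\delta w_n)$, where $F_\delta$ is a real section of $(L^k)^{\oplus r}$. By Bertini, transverse real sections are dense among real sections. So we may take every $F_\delta$ transverse to zero on $X$.

Apply this to $\tilde P(w)=P(w',\kappa T_e(w_n))$, where $\overline U\subset(-\kappa,\kappa)^n$. Its monomials satisfy (2), and $M(\tilde P)$ contains $e$ disjoint relatively compact open copies of $U$. By Lemma 4, the real locus of $Z=F_\delta^{-1}(0)$ contains $e=a^nV$ disjoint open copies of $U$ for small $\delta$. The bound on $b(Z)$ follows from (1), after increasing $K$. ∎

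## 4. Proof of Theorem 2 in the symplectic setting

### 4.1 Positive families

Fix an $\omega$-compatible almost complex structure $J$ for which $c$ is antiholomorphic, and fix $0<\theta\le1$. Write a complex-valued covector as $\alpha=\alpha'+\alpha''$, with $\alpha'$ complex linear and $\alpha''$ antilinear.

Call a family $\alpha_1,\dots,\alpha_l$ of such covectors at a point *positive* if
$$|\alpha''|<\theta|\alpha'|\quad\text{for all }\alpha=\textstyle\sum\lambda_j\alpha_j\text{ with }\lambda\in\mathbb C^l\setminus\{0\}.$$
A section of a sum of line bundles is *positive at a zero* if the components of its differential there form a positive family. It is *positive* if it is positive at all its zeros.

**(P1)** Positivity of a family is an open condition. It is preserved by composition with a surjective complex linear map. In particular, suppose that functions $f_1,\dots,f_l$ have a positive family of differentials on an open set, and that $\Phi$ is holomorphic. Then $\Phi(f)$ is positive at every zero where $\Phi$ is a submersion. Also, if a section is positive at its zeros in a compact set, so is every $C^1$-close section.

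**(P2)** A positive family defines a surjection $T_xX\to\mathbb C^l$, so $l\le n$. Its kernel is symplectic, and the symplectic orientation of the kernel is the induced one.

To prove (P2), note that the form dual to $\omega$, evaluated on $(\operatorname{Re}\alpha,\operatorname{Im}\alpha)$, is a non-zero constant times $|\alpha'|^2-|\alpha''|^2$. So $\operatorname{Re}\alpha\ne0$ for every nontrivial combination $\alpha$, which gives surjectivity. The annihilator of the kernel consists of the covectors $\operatorname{Re}\alpha$, and it contains $\operatorname{Im}\alpha=\operatorname{Re}(-i\alpha)$. It is therefore symplectic, and so is the kernel. For the orientations, use the homotopy $\alpha_j'+\tau\alpha_j''$, $0\le\tau\le1$, through positive families.

Thus any positive real section of $(L^k)^{\oplus r}$ defines a real complete intersection.

### 4.2 Input from Donaldson's theory

Let $E$ be a sum of Hermitian line bundles with real structures, and let $\sigma_a$ be a sequence of sections of $E\otimes L^a$. Measure derivatives in the metric $a\,\omega(\cdot,J\cdot)$.

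The sequence is *asymptotically holomorphic* (AH) if it is bounded in $C^2$ and $\|\bar\partial\sigma_a\|_{C^1}=O(a^{-1/2})$. It is *uniformly transverse* if there is $\eta>0$ such that, for large $a$, $\nabla\sigma_a$ has a right inverse of norm less than $1/\eta$ wherever $|\sigma_a|<\eta$. This property survives perturbations that are $C^1$-small compared with $\eta$. The definitions show that an AH uniformly transverse sequence is positive for large $a$.

We use two published results.

> **(G)** [Ga, Proposition 2, the real version of Théorème 5 there.] Every real AH sequence has an arbitrarily $C^1$-small perturbation that is real, AH and uniformly transverse.

> **(L)** [Au, §5, the Lefschetz theorem.] If $\operatorname{rank}E<n$, the zero sets of an AH uniformly transverse sequence are connected for large $a$.

### 4.3 A configuration whose base points are real

**Proposition 7.** *There are an integer $a\geq1$, real sections $s_1,\dots,s_n$ of $L^a$, and real sections $t_1,\dots,t_n$ of $L^{a+1}$ with the following properties, where $Y_j=\{s_1t_1=\dots=s_jt_j=0\}$.*

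*(i) For each $j$ and each $x\in Y_j$, those of $s_1,t_1,\dots,s_j,t_j$ that vanish at $x$ have a positive family of differentials at $x$.*

*(ii) The set $B=\{s_1=\dots=s_n=0\}$ consists of $a^nV$ points, all in $\mathbb RX$.*

*(iii) The sections are analytic for some real-analytic structure on $X$ and $L$.*

*Proof.* **Step 1: positivity.** Choose $p\in\mathbb RX$, and Darboux coordinates $z_j$ at $p$ whose differentials at $p$ are complex linear and real. Let $\sigma_{a,p}$ be Donaldson's Gaussian peak section [Do], normalized to be a real unit vector at $p$. For $j<n$, start with $s_j$ equal to the average of $\sqrt a\,z_j\sigma_{a,p}$ and its conjugate. Start with the other sections equal to zero. This is a real AH sequence.

On $\mathbb RX$, the tuple $(s_1,\dots,s_{n-1})$ is a section of a real vector bundle of rank $n-1$. It vanishes at $p$, its differential there has a uniformly bounded right inverse, and it is bounded in $C^2$. So every real perturbation of sufficiently small $C^1$ size, independent of $a$, still has a zero on $\mathbb RX$.

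Apply (G) in turn to each non-empty subfamily of the $2n$ sections. Take each perturbation small enough to preserve the transversality already obtained, and keep their total size small. For a large $a$, which we now fix, every subfamily is positive. In particular (i) holds. Moreover
$$C=\{s_1=\dots=s_{n-1}=0\}$$
is a $c$-invariant symplectic surface with a real point, and it is connected by (L).

Put $W=\{t_1\cdots t_n=0\}$. By (i) and (P2), the set $C\cap W$ is finite and disjoint from $B$. For the same reason, the zeros of $s_n|_C$ are nondegenerate and of index $+1$. Their number is the Euler number $a^nV$ of $(L^a)^{\oplus n}$.

**Step 2: making $B$ real.** Suppose that $x\neq c(x)$ belong to $B$. The quotient $C/c$ is a connected surface with non-empty boundary. Join the image of $x$ to the boundary by an embedded arc that avoids the images of $C\cap W$ and of the other points of $B$. A thin neighbourhood of this arc lifts to an invariant disc $\Delta\subset C\setminus W$ with $\Delta\cap B=\{x,c(x)\}$.

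Identify $\Delta$ with $\{|\zeta|\le1\}$, preserving orientation, so that $c$ becomes conjugation. In a real trivialization, $s_n|_\Delta$ is a real function $f$ with winding number $2$ along $\partial\Delta$.

At each of the points $y=\pm\frac12$, choose a non-zero real, complex linear covector $\ell_y$ on $T_yX$ that is orthogonal to $(ds_1)',\dots,(ds_{n-1})'$. This is possible because the orthogonal line is invariant under conjugation. The family $(ds_1,\dots,ds_{n-1},\ell_y)$ is positive: adding a multiple of $\ell_y$ to a combination of the $ds_j$ leaves its antilinear part unchanged and does not shorten its linear part.

Consequently $\ell_y|_{T_yC}$ preserves orientation and commutes with conjugation. So it has the form $u+iv\mapsto\lambda u+i\mu v$ with $\lambda\mu>0$. Choose the sign of $\ell_y$ so that $\lambda$ and $\mu$ have the sign of $y$.

Put $w=\zeta-y$. Near $w=0$, both $h=\zeta^2-\frac14$ and $h=\ell_y(w)$ satisfy
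$$\operatorname{sign}(y)\operatorname{Re}(\bar wh)\ge \text{const}\cdot|w|^2$$
with a positive constant. Interpolating between them with a radial cut-off therefore creates no zeros. We obtain a real function $f_0$ on $\Delta$ whose only zeros are the two points $y$, with differentials $\ell_y|_{T_yC}$.

Near $\partial\Delta$, the quotient $f/f_0$ is real, nowhere zero, and has winding number $0$. So it equals $\pm e^\phi$, where $\phi(\bar\zeta)=\overline{\phi(\zeta)}$. Extend $\phi$ over $\Delta$ with the same symmetry, and replace $f$ by $\pm e^\phi f_0$. This changes $s_n|_C$ only in the interior of $\Delta$.

Extend the change to $X$, with support disjoint from $W$ and from the other points of $B$. Choose its normal derivative at each $y$ so that the new $ds_n(y)$ equals $\pm e^{\phi(y)}\ell_y$. Averaging with the conjugate makes the extension real and keeps these properties.

Condition (i) still holds. For $j<n$ it does not involve $s_n$. Nothing has changed near $W$. A point of $Y_n\setminus W$ lies in $B$, so it is either one of the two new points or an old point near which nothing has changed. We have thus replaced a conjugate pair in $B$ by two real points. Repeating this gives (ii).

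**Step 3: analyticity.** The circle action and the involution define a smooth $O(2)$-action on the unit circle bundle of $L$. A smooth action of a compact Lie group is analytic for some compatible analytic structure [Il]. So we may assume that $X$, $L$ and the involutions are analytic. Approximate the sections in $C^1$ by analytic sections, and average them to make them real.

Condition (i) says that finitely many specified subfamilies are positive sections, so it persists. Near each old point of $B$ there is exactly one new point of $B$, which is real by uniqueness, and there are no others. So (ii) persists. ∎

These data are now fixed, independently of $k$.

### 4.4 A singular complete intersection

Fix $\xi_1,\dots,\xi_{n+1}\in\mathbb R^r$ such that any $r$ of them are linearly independent. Thus every nontrivial complex linear relation among them has at least $r+1$ non-zero coefficients.

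For large $k$, write
$$k=ma+q(a+1),\qquad 1\le q\le a .$$
Then $k/a-(a+1)\le m\le k/a$, and we may assume $m>q$. Put $u_j=s_j^mt_j^q$. This is a real section of $L^k$, and $Y_j=\{u_1=\dots=u_j=0\}$.

**Lemma 8.** *There are $\varepsilon_1,\dots,\varepsilon_n>0$, depending on $k$, such that $G=\sum_{j=1}^n\varepsilon_ju_j\xi_j$ is positive at all its zeros outside $Y_n$.*

*Proof.* We choose the $\varepsilon_j$ inductively so that $G_j=\sum_{i\le j}\varepsilon_iu_i\xi_i$ is positive at its zeros outside $Y_j$. For $j=0$, with $Y_0=X$, there is nothing to prove.

Suppose $\varepsilon_1,\dots,\varepsilon_{j-1}$ are chosen. We claim that each $x\in Y_{j-1}$ has an open neighbourhood $N_x$ such that, for *every* $\varepsilon_j>0$, the section $G_j$ is positive at its zeros in $N_x\setminus Y_j$.

If $x\in Y_j$, put $l=j$ and use any trivialization of $L^k$ near $x$. Otherwise put $l=j-1$ and trivialize $L^k$ by $u_j$, so that $u_j=1$. In both cases, each $u_i$ with $i\le l$ is a nowhere vanishing function times a non-constant monomial in those of $s_i,t_i$ that vanish at $x$. Absorb a root of this function into one of the vanishing factors. This only multiplies the differential of that factor at $x$ by a non-zero constant.

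By (i) and (P1), we obtain functions $f=(f_1,\dots,f_N)$ whose differentials form a positive family on a neighbourhood $N_x$, such that $u_1,\dots,u_l$ are non-constant monomials in disjoint sets of these functions. Thus $G_j=\Phi(f)$ for a polynomial map $\Phi$.

At a zero of $G_j$ in $N_x\setminus Y_j$, the relation $\sum_{i\le j}\varepsilon_iu_i\xi_i=0$ is nontrivial. So at least $r+1$ of the $u_i$ are non-zero there, and at least $r$ of these have $i\le l$. For each such $i$, the derivative of $\Phi$ with respect to a variable occurring in $u_i$ is a non-zero multiple of $\xi_i$. Hence $\Phi$ is a submersion there, and (P1) proves the claim.

The set $X\setminus\bigcup N_x$ is compact and disjoint from $Y_{j-1}$, so $G_{j-1}$ is positive at its zeros in this set. The same then holds for $G_j$ when $\varepsilon_j$ is small. ∎

Let $Z_0=G^{-1}(0)$. It is a compact analytic set, hence triangulable.

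For a locally compact space $S$, let $b_c(S)$ be the total dimension of its compactly supported cohomology. If $S'\subset S$ is closed, the long exact sequence gives
$$b_c(S)\le b_c(S')+b_c(S\setminus S'),\qquad b_c(S\setminus S')\le b_c(S)+b_c(S').\tag{3}$$
We have $b_c=b$ for compact polyhedra and, by Poincaré duality, for manifolds.

**Lemma 9.** *We have $b(Z_0)=O(m^{n-1})$, uniformly in $\varepsilon_1,\dots,\varepsilon_n$.*

*Proof.* For $I\subset\{1,\dots,n\}$, let $Z_I\subset Z_0$ be the set where $s_j\neq0$ exactly for $j\in I$. Then $Z_\emptyset=B$.

Let $I\ne\emptyset$ and $j_0=\min I$. On $Z_I$ write, uniquely,
$$\frac{s_j}{s_{j_0}}=\rho_j\exp\frac{2\pi i(l_j+\varphi_j)}m\qquad(j\in I),$$
with $\rho_j>0$, $l_j\in\{0,\dots,m-1\}$ and $\varphi_j\in[0,1)$. Note that $l_{j_0}=\varphi_{j_0}=0$. Divide $Z_I$ into pieces by fixing the integers $l_j$ and the set of $j$ for which $\varphi_j=0$. These pieces are the preimages of the $(2m)^{|I|-1}$ open cells of a cell decomposition of the torus of arguments.

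Order all pieces first by $|I|$ and then by the dimension of the cell. Every initial union is closed in $Z_0$. There are $O(m^{n-1})$ pieces, so by (3) it suffices to bound $b_c$ of a piece by a constant.

On a piece, the equation $G=0$ reads
$$\sum_{j\in I}\varepsilon_j\,e^{m\log\rho_j}\,e^{2\pi i\varphi_j}\,t_j^q\,\xi_j=0 .$$
Regard $m$, the $l_j\in[0,m-1]$ and the $\varepsilon_j$ as real parameters. The sections $s_j,t_j$ are fixed and analytic on a compact manifold, and $q$ takes finitely many values. In the last two displayed formulas, sine and cosine are evaluated only on $[0,2\pi]$. Hence all the pieces belong to finitely many families definable in the structure $\mathbb R_{\rm an,exp}$.

This structure is o-minimal [DM]. In an o-minimal structure, a definable family contains only finitely many homeomorphism types, and each definable set is homeomorphic to a union of open simplices of a finite complex [Dr, Chapters 8 and 9]. This gives the required constant. ∎

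### 4.5 Smoothing

Let $x\in Y_n$. By (i) and (P2), exactly one of $s_j,t_j$ vanishes at $x$ for each $j$, and these $n$ sections give a chart at $x$. In particular $Y_n$ is finite. It does not depend on $k$.

Absorbing roots of nowhere vanishing functions as before, we get a chart $z=(z_1,\dots,z_n)$ centred at $x$, with a positive family of differentials, in which
$$G=H_x(z):=\sum_{j=1}^n\pm z_j^{e_j}\xi_j .$$
Here $e_j=m$ if $s_j(x)=0$, and $e_j=q$ otherwise. If $x$ is real, we use real trivializations and choose the signs so that the roots are taken of functions positive at $x$. The chart is then real. At a pair of conjugate points we use conjugate charts and trivializations. We take the domains of all these charts pairwise disjoint.

For each $x\in Y_n$ we now choose a real polynomial map $Q_x$ such that $0$ is a regular value of $H_x+Q_x:\mathbb C^n\to\mathbb C^r$. We denote its zero set by $A_x$.

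**Points $x\in Y_n\setminus B$.** Take the constant map $Q_x=\xi_{n+1}$. At a point of $A_x$, at least $r$ coordinates are non-zero, so $0$ is a regular value.

The variety $A_x$ is the preimage, under $z\mapsto(\pm z_j^{e_j})_j$, of the fixed affine space $\{\sum_j w_j\xi_j+\xi_{n+1}=0\}$. Fix a semialgebraic triangulation of this space into finitely many open simplices, compatible with the coordinate hyperplanes. Over each simplex the map is a trivial covering. Its degree is at most $\prod e_j\le qm^{n-1}$, because some $e_j$ equals $q$. By (3),
$$b(A_x)=O(m^{n-1}).\tag{4}$$

**Points $x\in B$.** Here $x$ is real and $H_x$ is homogeneous of degree $m$. Take $K\ge a+2$, so that the given map $P$ has degree less than $m$. Put $Q_x=\lambda(P+w)$, with $\lambda>0$ large and $w\in\mathbb R^r$ small.

The critical values of a complex polynomial map lie in a proper algebraic subset. So we can choose $w$ such that $0$ is a regular value of $\lambda^{-1}H_x+P+w$. By Lemma 4, $\mathbb RA_x$ contains a bounded open copy of $U$.

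A non-zero zero of $H_x$ has at least $r+1$ non-zero coordinates, so $H_x$ is a submersion there. Hence the projective closure of $A_x$ is a smooth complete intersection of multidegree $(m,\dots,m)$, transverse to the hyperplane at infinity. Applying (1) in $\mathbb P^n$ and $\mathbb P^{n-1}$, and then (3), gives
$$b(A_x)\le\gamma m^n+O(m^{n-1}).\tag{5}$$
The constants in (4) and (5) do not depend on $P$ or $U$.

**Gluing.** In the chart at $x$, for $\delta>0$, set
$$\delta\cdot z=(\delta^{1/e_j}z_j)_j,\qquad\|z\|^2=\sum_j|z_j|^{2e_j}.$$
Then $H_x(\delta\cdot z)=\delta H_x(z)$ and $\|\delta\cdot z\|=\delta\|z\|$.

Choose $\rho>0$ small and let $D_x=\{\|z\|\le\rho\}$. Let $\chi_x$ be a cut-off function of $\|z\|$, compactly supported in the chart and equal to $1$ near $D_x$, with the same profile at conjugate points. Define the real section
$$F_\delta=G+\sum_{x\in Y_n}\chi_x(z)\,\delta\,Q_x(\delta^{-1}\cdot z).$$
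Each $Q_x$ is constant, or has degree less than $m=e_1=\dots=e_n$. So $F_\delta\to G$ in $C^\infty$ as $\delta\to0$.

Near $D_x$ we have
$$F_\delta(z)=\delta\,(H_x+Q_x)(\delta^{-1}\cdot z),$$
so $F_\delta$ is positive at its zeros there, by (P1). On the compact set $X'=X\setminus\bigcup\operatorname{int}D_x$, it is positive at its zeros for small $\delta$, by Lemma 8 and (P1). Hence $Z=F_\delta^{-1}(0)$ is a real symplectic complete intersection of degree $k$.

Rescaling identifies $Z\cap D_x$ with $A_x\cap\{\|z\|\le\rho/\delta\}$. For $x\in B$ this identification respects conjugation. So for small $\delta$, each of the $a^nV$ sets $D_x$ with $x\in B$ contains an open subset of $\mathbb RZ$ diffeomorphic to $U$. This proves assertion 1 of Theorem 2.

For assertion 2, note that $\|z\|^2$ is a proper polynomial function on $A_x$, with finitely many critical values. So for small $\delta$, the set $Z\cap D_x$ is homotopy equivalent to $A_x$.

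The set $\{H_x=0\}$ is invariant under the dilations. Hence $Z_0\cap D_x$ is contractible, and $Z_0$ is transverse to $\partial D_x$. For small $\delta$, the manifolds with boundary $Z\cap X'$ and $Z_0\cap X'$ are therefore diffeomorphic. With $D=\bigcup D_x$, excision gives
$$H_*(Z,Z\cap D)\cong H_*(Z_0,Z_0\cap D).$$
The exact sequences of these two pairs, Lemma 9, (4) and (5) now give
$$b(Z)\le\sum_{x\in Y_n}b(A_x)+b(Z_0)+|Y_n|\le a^nV\gamma m^n+O(m^{n-1}).$$
Since $am\le k$, assertion 2 follows after increasing $K$. This completes the proof of Theorem 2, and hence of Theorem 1 and Corollary 3. ∎

**Remark (irrational forms).** The number $\theta$ was arbitrary. As $\theta\to0$, kernels of positive families approach $J$-complex subspaces uniformly. So the tangent spaces of our submanifolds can be made as close to $J$-complex as we wish, uniformly in $k$.

If $\omega$ is irrational, choose as in [Ga, Lemme 1] a nearby rational form $\tilde\omega$ with $c^*\tilde\omega=-\tilde\omega$. Choose $J$ compatible with $\tilde\omega$ and tamed by $\omega$. For small $\theta$, the theorems applied to a multiple $N\tilde\omega$ give real submanifolds dual to $(kN[\tilde\omega])^r$ that are symplectic for both $\tilde\omega$ and $\omega$.
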